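\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}

\title{A splitting theorem for stable phase transitions on three-manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we classify the stable solutions of the Allen--Cahn equation on all complete three-manifolds with nonnegative Ricci curvature: a nonconstant stable solution forces the manifold to split off a line, and it is the one-dimensional transition along that line. We assume neither energy growth nor bounded geometry, and the result holds for a class of double-well potentials. The proof uses surfaces of prescribed weighted mean curvature to show that stability forces equality in Modica's estimate. The dimension is sharp: in every dimension at least four we construct a nonconstant stable solution on a complete manifold with positive sectional curvature.
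\end{abstract}

\section{Introduction and Main Results}

In what follows $(\M,g)$ is a smooth, connected and complete Riemannian manifold without boundary, of dimension $m$ and with $\Ric\ge0$. We study classical solutions of
\begin{equation}\label{eqn:poisson}
-\Delta u+f(u)=0\qquad\text{on }\M,
\end{equation}
where $f=F'$ and $F\ge0$ is a double-well potential. The model case is the Allen--Cahn equation
\begin{equation}\label{eqn:AC}
-\Delta u+u^3-u=0,
\end{equation}
for which $F(s)=(1-s^2)^2/4$. A solution is called \emph{stable} if
\begin{equation}\label{eqn:stable}
Q_u(\xi):=\int_\M |\nabla\xi|^2+f'(u)\xi^2\ \ge\ 0\qquad\forall\,\xi\in\Lip_c(\M),
\end{equation}
where $\Lip_c$ stands for the Lipschitz functions with compact support.

\medskip

Bounded solutions of \eqref{eqn:poisson} satisfy the estimate
\begin{equation}\label{eqn:modica}
\frac12|\nabla u|^2\le F(u)\qquad\text{on }\M,
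\end{equation}
due to Modica \cite{Mod} in $\R^m$ and to Ratto and Rigoli \cite{RR} on manifolds (see also Proposition 2 of \cite{FO}). Farina and Oc\'ariz \cite{FO}, extending a Euclidean result of \cite{CGS}, proved that if a nonconstant solution attains equality in \eqref{eqn:modica} at one point, then $\M=\N\times\R$ and $u$ depends only on the last variable.

The question behind such results is whether the same conclusion follows from stability alone. This is the Riemannian form of the stable De Giorgi conjecture. After the work \cite{FSV}, Farina, Mari and Valdinoci \cite{FMV} gave a positive answer, for every $f$, when $\M$ is parabolic or when $\int_{B_R}|\nabla u|^2=o(R^2\log R)$. This covers $m=2$. For $m=3$ the boundedness of $u$ only gives an energy bound of order $R^3$. Even the case $\M=\R^3$ of \eqref{eqn:AC} was settled only recently, by Liu, Luo, Wang, Wei, Wei and Wu \cite{LLW1} and by Chan, Fern\'andez-Real, Figalli, Florit-Simon and Serra \cite{CFFFS}.

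\medskip

Our main result answers the question for \eqref{eqn:AC} on every three-manifold with $\Ric\ge0$.

\begin{thm}\label{thm:AC}
Let $m=3$ and let $u$ be a stable solution of \eqref{eqn:AC}. Then either $u\equiv1$, or $u\equiv-1$, or $\M$ is isometric to a product $\N\times\R$, where $\N$ is a complete surface of nonnegative curvature, in such a way that
\[
u(p,t)=\tanh\big(t/\sqrt2\big).
\]
\end{thm}

\begin{remark}
Conversely, $\tanh(t/\sqrt2)$ is stable on every product $\N\times\R$. By the Cheeger--Gromoll theorem \cite{CG}, a complete three-manifold with $\Ric\ge0$ therefore carries a nonconstant stable solution if and only if it contains a line. If $\Ric>0$ at one point, the only stable solutions are $\pm1$. Theorem \ref{thm:AC} is the counterpart for phase transitions of the rigidity of complete stable minimal surfaces in these manifolds \cite{FCS,SY}.
\end{remark}

\begin{remark}
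The proofs in \cite{LLW1,CFFFS} rest on the second order estimates of Wang and Wei for clustering transition layers. Those estimates are not available under a lower Ricci bound alone, where the curvature may be unbounded and no lower bound on the injectivity radius is given. Our argument does not use them, nor any regularity of the level sets of $u$. In particular, it gives a new and short proof of the result in $\R^3$.
\end{remark}

The quartic form of the potential is not essential, and neither is its symmetry. We shall assume that
\begin{equation}\label{eqn:H}
F\in C^\infty(\R),\quad F\ge0,\quad F(\pm1)=0,\qquad F>0\ \text{ and }\ \big(\sqrt F\big)''<0\ \text{ on }(-1,1).
\end{equation}
We denote by $\varphi:\R\to(-1,1)$ the solution of $\varphi'=\sqrt{2F(\varphi)}$ with $\varphi(0)=0$.

\begin{thm}\label{thm:general}
Let $m=3$, assume \eqref{eqn:H}, and let $u:\M\to[-1,1]$ be a stable solution of \eqref{eqn:poisson}. Then equality holds everywhere in \eqref{eqn:modica}. Moreover, either $u\equiv\pm1$, or $\M$ is isometric to $\N\times\R$, with $\N$ as in Theorem \ref{thm:AC}, and $u(p,t)=\varphi(t)$.
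\end{thm}

\begin{remark}
The last condition in \eqref{eqn:H} says that $2FF''-(F')^2<0$. This function vanishes at $\pm1$ and its derivative is $2FF'''$. Hence the condition holds whenever $F'''$ is first negative and then positive on $(-1,1)$. Examples are all double wells with $F''''>0$ on $(-1,1)$, and the sine-Gordon potential $1+\cos(\pi s)$. Our proof uses the concavity of $\sqrt F$ in an essential way, and we do not know whether it can be removed.
\end{remark}

Monotone solutions, as in the original conjecture of De Giorgi, are a special case.

\begin{cor}\label{cor:killing}
Let $m=3$, assume \eqref{eqn:H}, and let $u:\M\to[-1,1]$ solve \eqref{eqn:poisson}. Suppose that $\langle\nabla u,T\rangle$ is nonnegative and not identically zero for some Killing field $T$. Then $\M=\N\times\R$ and $u(p,t)=\varphi(t)$.
\end{cor}

The next result shows that three is the last dimension in which stability implies splitting.

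\begin{thm}\label{thm:example}
Let $m\ge4$. If $\varepsilon>0$ is small enough, the hyperboloid
\[
\M_\varepsilon=\Big\{\big(x,\sqrt{1+\varepsilon^2|x|^2}\,\big):x\in\R^m\Big\}\subset\R^{m+1},
\]
which is complete and has positive sectional curvature, carries a nonconstant stable solution $u:\M_\varepsilon\to(-1,1)$ of \eqref{eqn:AC}.
\end{thm}

\begin{remark}
The threshold differs from the Euclidean one. Stable solutions that are not one-dimensional exist in $\R^8$ \cite{PW}. For $m\le7$ they are excluded in \cite{LLW2} under the energy bound $O(R^{m-1})$, and the removal of this bound is announced in \cite{OAI}. We use none of these results. Theorem \ref{thm:example} is modelled on the stable minimal hypersurface in a positively curved four-manifold described in \cite{CLS}.
\end{remark}

The main tool in the proof of Theorem \ref{thm:general} is the following alternative, in which no equation appears.

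\begin{prop}\label{prop:alternative}
Let $m=3$ and let $\ell,h\in C^\infty(\M)$ satisfy
\begin{equation}\label{eqn:S}
S:=\frac12h^2-|\nabla h|-\Delta\ell-\frac12|\nabla\ell|^2>0\qquad\text{on }\M.
\end{equation}
Then, for at least one choice of the sign,
\begin{equation}\label{eqn:alternative}
\pm\int_\M h\,\zeta\,e^\ell\le\int_\M|\nabla\zeta|\,e^\ell\qquad\text{for all }0\le\zeta\in\Lip_c(\M).
\end{equation}
\end{prop}

We apply it with
\begin{equation}\label{eqn:choice}
e^\ell=\sqrt{2F(u)}\,\psi,\qquad h=-\frac{2f(u)}{\sqrt{2F(u)}},
\end{equation}
where $\psi$ is a positive solution of the linearized equation. For this choice $S$ is a sum of two squares, one of which measures the defect in Modica's estimate. So \eqref{eqn:S} holds if \eqref{eqn:modica} is strict everywhere. We then show that either of the inequalities \eqref{eqn:alternative} implies quadratic growth of the energy, and this is incompatible with strict inequality in \eqref{eqn:modica}.

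Proposition \ref{prop:alternative} is proved in Section 2 and the energy bound in Section 3. The last two sections contain the proofs of the theorems.

\section{Proof of Proposition \ref{prop:alternative}}

We use Gromov's $\mu$-bubbles \cite{Gro}, in the weighted form of Chodosh and Li \cite{CL}. The rearrangement of the second variation is of the kind used in spectral splitting theorems, such as \cite{APX}. In those works $h$ blows up in order to confine the bubble. Here $h$ is smooth, the bubble need not be compact, and it is the failure of \eqref{eqn:alternative} that makes it nonempty. The last step follows \cite{FCS,SY} and relies on two results of Fischer-Colbrie and Schoen.

\begin{lemma}[Theorems 1 and 2 of \cite{FCS}]\label{lem:FCS}
\leavevmode
\begin{itemize}
\item[(i)] Let $q$ be a smooth function on a complete, connected, noncompact manifold. If $\int|\nabla\eta|^2+q\eta^2\ge0$ for all $\eta\in C_c^\infty$, then $\Delta w=qw$ has a positive solution.
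\item[(ii)] For a complete conformal metric on the unit disc, with Gauss curvature $K$, the equation $\Delta w=Kw$ has no positive solution.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:alternative}]
Suppose that \eqref{eqn:alternative} fails for both signs.

\medskip
\noindent\emph{Step 1: a nontrivial minimizer.}
For a set $E$ of locally finite perimeter and a bounded open set $\Omega$, put
\[
J(E;\Omega)=\int_{\partial^*E\cap\Omega}e^\ell\,d\mathcal H^2-\int_{E\cap\Omega}h\,e^\ell .
\]
We call $E$ a minimizer if $J(E;\Omega)\le J(E';\Omega)$ whenever $\Omega$ is bounded and $E\triangle E'\Subset\Omega$.

A minimizer exists. Indeed, take an exhaustion of $\M$ by smooth bounded open sets $\Omega_j\Subset\Omega_{j+1}$ (with $\Omega_j=\M$ if $\M$ is compact). By the direct method, there is a set $E_j$ minimizing $J(\,\cdot\,;\Omega_j)$ among all subsets of $\Omega_j$. For $j>k$, comparison with $E_j\setminus\Omega_k$ bounds the perimeter of $E_j$ in $\Omega_k$ independently of $j$. Hence a subsequence converges in $L^1_{\rm loc}$ to a set $E$, and $E$ is a minimizer by the usual cut-and-paste argument (see Section 21.5 of \cite{Mag}).

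Since \eqref{eqn:alternative} fails, there are $0\le\zeta_\pm\in\Lip_c(\M)$ with $\int(|\nabla\zeta_\pm|\mp h\zeta_\pm)e^\ell<0$. By the coarea formula, suitable superlevel sets $D_\pm$ of $\zeta_\pm$ are bounded sets of finite perimeter with
\[
\int_{\partial^*D_\pm}e^\ell\,d\mathcal H^2\mp\int_{D_\pm}h\,e^\ell<0 .
\]
For large $\Omega$ these inequalities read $J(D_+;\Omega)<J(\emptyset;\Omega)$ and $J(\M\setminus D_-;\Omega)<J(\M;\Omega)$. Thus neither $\emptyset$ nor $\M$ is a minimizer. As $\M$ is connected, $\partial^*E\ne\emptyset$.

The first term of $J$ is the perimeter for the smooth metric $e^\ell g$, so $J$ is a prescribed mean curvature functional. By the interior regularity theory in dimension less than eight (see \cite{Mag,Mor,CL}), after changing $E$ on a null set, $\partial E$ is a smooth, properly embedded surface. Let $\Sigma$ be one of its components. It is complete, and it has a global outer unit normal $\nu$.

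\medskip
\noindent\emph{Step 2: the second variation.}
Let $A$ be the second fundamental form of $\Sigma$, let $A^\circ$ be its trace-free part, and let $H=\dv_\Sigma\nu$. The first variation of $J$ gives
\begin{equation}\label{eqn:first}
H+\ell_\nu=h\qquad\text{on }\Sigma,
\end{equation}
where the subscript denotes the normal derivative. The second variation gives
\[
0\le\int_\Sigma\Big[|\nabla_\Sigma\phi|^2+\big(\nabla^2\ell(\nu,\nu)-h_\nu-|A|^2-\Ric(\nu,\nu)\big)\phi^2\Big]e^\ell\qquad\forall\,\phi\in C_c^\infty(\Sigma).
\]
We take $\phi=e^{-\ell/2}\eta$, write $\nabla^2\ell(\nu,\nu)=\Delta\ell-\Delta_\Sigma\ell-H\ell_\nu$, and integrate $\eta^2\Delta_\Sigma\ell$ by parts. This yields
\begin{align*}
0\le\int_\Sigma&|\nabla_\Sigma\eta|^2+\eta\langle\nabla_\Sigma\eta,\nabla_\Sigma\ell\rangle+\frac14|\nabla_\Sigma\ell|^2\eta^2\\
&+\big(\Delta\ell-H\ell_\nu-h_\nu-|A|^2-\Ric(\nu,\nu)\big)\eta^2 .
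\end{align*}
By \eqref{eqn:S}, \eqref{eqn:first} and $-h_\nu\le|\nabla h|$,
\[
\Delta\ell-H\ell_\nu-h_\nu\le\frac12(H+\ell_\nu)^2-\frac12|\nabla\ell|^2-H\ell_\nu-S=\frac12H^2-\frac12|\nabla_\Sigma\ell|^2-S .
\]
Moreover, $\eta\langle\nabla_\Sigma\eta,\nabla_\Sigma\ell\rangle\le|\nabla_\Sigma\eta|^2+\frac14|\nabla_\Sigma\ell|^2\eta^2$. Since $\Sigma$ has dimension two, $|A|^2-\frac12H^2=|A^\circ|^2$. Therefore
\begin{equation}\label{eqn:bubble}
\int_\Sigma\big(|A^\circ|^2+\Ric(\nu,\nu)+S\big)\eta^2\le2\int_\Sigma|\nabla_\Sigma\eta|^2\qquad\forall\,\eta\in C_c^\infty(\Sigma).
\end{equation}

\medskip
\noindent\emph{Step 3: the contradiction.}
If $\Sigma$ is compact, the choice $\eta=1$ contradicts $S>0$. Suppose that $\Sigma$ is noncompact, and let $K$ be its Gauss curvature. Since $\Ric\ge0$, we have $\Scal\ge\Ric(\nu,\nu)$, and the Gauss equation gives
\[
2K=\Scal-2\Ric(\nu,\nu)+\frac12H^2-|A^\circ|^2\ge-\Ric(\nu,\nu)-|A^\circ|^2 .
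\]
By \eqref{eqn:bubble}, $\int_\Sigma|\nabla_\Sigma\eta|^2+K\eta^2\ge0$ for all $\eta\in C_c^\infty(\Sigma)$. Lemma \ref{lem:FCS}(i) provides a positive solution of $\Delta_\Sigma w=Kw$, which lifts to the universal cover $\widetilde\Sigma$. By Lemma \ref{lem:FCS}(ii) and the uniformization theorem, $\widetilde\Sigma$ is conformal to $\mathbb C$. Hence every positive superharmonic function on $\Sigma$ is constant.

Now choose a smooth function $S_0$ on $\Sigma$ with $0<2S_0\le S$. By \eqref{eqn:bubble} and Lemma \ref{lem:FCS}(i), the equation $\Delta_\Sigma w=-S_0w$ has a positive solution. It is superharmonic and not constant, a contradiction.
\end{proof}

\section{Some integral estimates for stable solutions}

In this section the dimension $m$ is arbitrary, $F$ satisfies \eqref{eqn:H}, and $u:\M\to(-1,1)$ is a stable solution of \eqref{eqn:poisson}. It is smooth by elliptic regularity. Constants denoted by $C$ or $C_0$ depend only on $F$ and $m$, and integrals are over $\M$ unless otherwise indicated.

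We begin with the one-dimensional profile. The function $W=\sqrt{2F}$ is concave on $[-1,1]$, so $W(s)\ge W(0)(1-|s|)$ there. Hence $F''(\pm1)>0$, and the restriction of $W$ to $[-1,1]$ is smooth up to the endpoints. The function $\varphi$ is a diffeomorphism from $\R$ onto $(-1,1)$ and solves $\varphi''=f(\varphi)$. Set
\[
\lambda=-W'(1)>0,\qquad\mu=W'(-1)>0,
\]
\[
b(t)=-\frac{\varphi''(t)}{\varphi'(t)}=-W'(\varphi(t)),\qquad a(t)=e^{\lambda t}\varphi'(t).
\]
The functions $b$ and $b'$ are bounded, and
\begin{equation}\label{eqn:b}
b'>0,\qquad b^2-b'=f'(\varphi),\qquad b(-\infty)=-\mu,\qquad b(+\infty)=\lambda .
\end{equation}
In particular, $\varphi'$ decays exponentially at $\pm\infty$. For $t\ge0$ we have $\lambda-b\le C(1-\varphi)\le C\varphi'$. Since $a'/a=\lambda-b>0$, it follows that $a$ is increasing and bounded. As $a\le\varphi'$ for $t\le0$, we also obtain
\begin{equation}\label{eqn:a}
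(\lambda-b)\,a\le C\varphi'\qquad\text{on }\R.
\end{equation}

As in \cite{CGS,FO}, we straighten the solution by means of the profile. Define
\[
v=\varphi^{-1}(u),\qquad\rho=\varphi'(v)=\sqrt{2F(u)},\qquad z=1-|\nabla v|^2=1-\frac{|\nabla u|^2}{2F(u)} .
\]
Modica's estimate \eqref{eqn:modica} says that $0\le z\le1$. In formulas on $\M$, we write $a$, $b$, $b'$ for $a(v)$, $b(v)$, $b'(v)$. For equation \eqref{eqn:AC} in $\R^3$, the formulas of the next lemma, except \eqref{eqn:Da}, appear in Lemma 2.1 of \cite{LLW1}, and so does \eqref{eqn:hardy1} below.

\begin{lemma}\label{lem:identities}
We have $\Delta v=-bz$, $\nabla\rho=-b\rho\nabla v$, and
\begin{align}
\frac{\Delta\rho}{\rho}&=f'(u)+b'z,\label{eqn:Drho}\\
\frac{\Delta a}{a}&=f'(u)+\lambda^2-2\lambda b+\big(b'-\lambda(\lambda-b)\big)z,\label{eqn:Da}\\
\Delta z-2b\langle\nabla v,\nabla z\rangle&\le2b'z-2|\nabla^2v|^2.\label{eqn:Dz}
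\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{eqn:poisson} reads $\varphi'(v)\Delta v+\varphi''(v)|\nabla v|^2=\varphi''(v)$, that is, $\Delta v=-bz$. The formula for $\nabla\rho$ is the chain rule. For any smooth function $k$ on $\R$ we get
\[
\Delta\big(k(v)\big)=k''(v)-\big(k''(v)+bk'(v)\big)z .
\]
For $k(t)=e^{ct}\varphi'(t)$ we have $k'=(c-b)k$ and $k''=((c-b)^2-b')k$. In view of \eqref{eqn:b}, the choices $c=0$ and $c=\lambda$ give \eqref{eqn:Drho} and \eqref{eqn:Da}. Finally, by Bochner's formula and $\Ric\ge0$,
\[
-\frac12\Delta z\ge|\nabla^2v|^2+\langle\nabla v,\nabla\Delta v\rangle=|\nabla^2v|^2-b'z|\nabla v|^2-b\langle\nabla v,\nabla z\rangle .
\]
Since $b'z\ge0$ and $|\nabla v|\le1$, this implies \eqref{eqn:Dz}.
\end{proof}

We shall repeatedly use Picone's identity: if $w$ is smooth and positive, then
\begin{equation}\label{eqn:picone}
\int w^2\Big|\nabla\frac\xi w\Big|^2=\int|\nabla\xi|^2+\frac{\Delta w}{w}\,\xi^2\qquad\forall\,\xi\in\Lip_c(\M).
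\end{equation}

\begin{lemma}\label{lem:hardy}
For every $\eta\in\Lip_c(\M)$,
\begin{align}
\int b'\rho^2z\,\eta^2&\le\int\rho^2|\nabla\eta|^2,\label{eqn:hardy1}\\
\int\rho^{5/2}z\,\eta^2&\le C\int\rho^2|\nabla\eta|^2.\label{eqn:hardy2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eqn:picone} and \eqref{eqn:Drho}, $\int\rho^2|\nabla\eta|^2=Q_u(\rho\eta)+\int b'\rho^2z\eta^2$. Hence \eqref{eqn:hardy1} follows from stability.

Next, consider the vector field $Z=\rho^{5/2}\big(\nabla z+\frac12bz\nabla v\big)$. Using Lemma \ref{lem:identities}, the bound $|\nabla z|\le2|\nabla^2v|$, and $|\nabla v|^2+z=1$, we find
\begin{align*}
\rho^{-5/2}\dv Z&=\Delta z-2b\langle\nabla v,\nabla z\rangle+\frac12b'z|\nabla v|^2-b^2z\Big(\frac54|\nabla v|^2+\frac12z\Big)\\
&\le-\frac12|\nabla z|^2+\frac52b'z-\frac12b^2z .
\end{align*}
We multiply by $\rho^{5/2}\eta^2$ and integrate by parts. Since $z\le1$,
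\[
2|\eta|\,|\nabla\eta|\,|Z|\le\rho^{5/2}\Big(\frac12|\nabla z|^2\eta^2+\frac14b^2z\eta^2+3|\nabla\eta|^2\Big),
\]
and so
\[
\frac14\int b^2\rho^{5/2}z\eta^2\le\frac52\int b'\rho^{5/2}z\eta^2+3\int\rho^{5/2}|\nabla\eta|^2 .
\]
The function $\rho$ is bounded, and $\inf_\R(b^2+b')>0$ by \eqref{eqn:b}. Thus the last inequality and \eqref{eqn:hardy1} give \eqref{eqn:hardy2}.
\end{proof}

We now show that an inequality of the form \eqref{eqn:alternative} improves the trivial energy bound by a full power of the radius. We denote by $B_R$ the geodesic balls centered at a fixed point $o\in\M$.

\begin{prop}\label{prop:energy}
Let $\psi>0$ solve $\Delta\psi=f'(u)\psi$ on $\M$. Suppose that, for one choice of the sign,
\begin{equation}\label{eqn:iso}
\pm2\int b\rho\psi\,\zeta\le\int\rho\psi\,|\nabla\zeta|\qquad\text{for all }0\le\zeta\in\Lip_c(\M).
\end{equation}
Then
\begin{equation}\label{eqn:energy}
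\int_{B_R}\frac12|\nabla u|^2+F(u)\le\int_{B_R}\rho^2\le C\,\frac{\vol(B_R)}{R}\qquad\forall\,R\ge1 .
\end{equation}
\end{prop}

\begin{proof}
The first inequality is \eqref{eqn:modica}. Replacing $u$ by $-u$ and $F(s)$ by $F(-s)$ preserves \eqref{eqn:H}, stability, $\rho$ and $\psi$, and it changes the sign of $b(v)=-W'(u)$. So we may assume that \eqref{eqn:iso} holds with the plus sign.

\medskip
\noindent\emph{Step 1: the test function.}
Let $0\le\eta\in\Lip_c(\M)$ and set
\[
\xi=a\eta,\qquad X=\rho\Big|\nabla\frac\xi\rho\Big|=a\,|\lambda\eta\nabla v+\nabla\eta|,\qquad Y=\psi\Big|\nabla\frac\xi\psi\Big| .
\]
With $\zeta=(\xi/\rho)(\xi/\psi)$, inequality \eqref{eqn:iso} gives $2\int b\xi^2\le\int\xi(X+Y)$. We multiply by $2\lambda$ and use
\[
2\lambda\xi X=\lambda^2\xi^2+X^2-(\lambda\xi-X)^2,\qquad2\lambda\xi Y\le\lambda^2\xi^2+Y^2 .
\]
The result is the first line of
\begin{align*}
\int(\lambda\xi-X)^2&\le\int X^2+Y^2+(2\lambda^2-4\lambda b)\xi^2\\
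&=2\int|\nabla\xi|^2+\Big(f'(u)+\lambda^2-2\lambda b+\frac12b'z\Big)\xi^2\\
&=2\int a^2|\nabla\eta|^2+\int\big(2\lambda(\lambda-b)-b'\big)a^2z\eta^2 .
\end{align*}
The second line follows from \eqref{eqn:picone} with $w=\rho$ and $w=\psi$, together with \eqref{eqn:Drho}. The third follows from \eqref{eqn:picone} with $w=a$, together with \eqref{eqn:Da}. Note that $\psi$ has disappeared.

Since $1-|\nabla v|\ge z/2$, we have $0\le\frac\lambda2az\eta\le(\lambda\xi-X)+a|\nabla\eta|$. Using $b'>0$, the boundedness of $a$, and \eqref{eqn:a}, we conclude that
\begin{equation}\label{eqn:step1}
\int a^2z^2\eta^2\le C_0\int|\nabla\eta|^2+C_0\int\rho\,az\,\eta^2 .
\end{equation}

\medskip
\noindent\emph{Step 2: an upper bound for the defect.}
Let $R\ge1$. Where $\rho^{3/2}\le1/R$, we have
\[
C_0\rho az\le\frac12a^2z^2+C\rho^2\le\frac12a^2z^2+\frac CR\rho^{1/2}.
\]
Where $\rho^{3/2}>1/R$, we have $C_0\rho az\le CR\rho^{5/2}z$. Hence \eqref{eqn:step1} and \eqref{eqn:hardy2} give
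\begin{equation}\label{eqn:step2}
\int a^2z^2\eta^2\le C\int|\nabla\eta|^2+\frac CR\int\rho^{1/2}\eta^2+CR\int\rho^2|\nabla\eta|^2 .
\end{equation}

\medskip
\noindent\emph{Step 3: the defect controls the energy.}
Let $G(t)=\int_{-\infty}^t\varphi'(s)^{1/2}\,ds$. Both $G$ and $G'$ are positive and bounded. Since $G''/G'=-b/2$, l'H\^opital's rule gives $G'/G\to\mu/2$ as $t\to-\infty$, while $b\to-\mu$. Thus $G'+bG<0$ on some half-line $(-\infty,t_0]$. On $[t_0,\infty)$ we have $a\ge a(t_0)>0$. It follows that $G'+bG\le Ca$ on $\R$, and so
\[
\dv\big(G(v)\nabla v\big)=\rho^{1/2}-\big(G'(v)+bG(v)\big)z\ge\rho^{1/2}-Caz .
\]
Multiplying by $\eta^2$ and integrating, we obtain
\begin{equation}\label{eqn:step3}
\int\rho^{1/2}\eta^2\le C\int az\,\eta^2+C\int\eta|\nabla\eta| .
\end{equation}

\medskip
\noindent\emph{Step 4: conclusion.}
Let $r$ be the distance from $o$ and let $\eta=e^{-r/R}$, so that $|\nabla\eta|\le\eta/R$. By the Bishop--Gromov inequality,
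\[
V:=\int\eta^2\le\sum_{k\ge0}e^{-2k}\vol\big(B_{(k+1)R}\big)\le C\vol(B_R).
\]
The functions $a$, $z$, $\rho$ are bounded. Therefore \eqref{eqn:step2} and \eqref{eqn:step3} hold for this $\eta$, as we see by applying them to $(\eta-1/j)^+$ and letting $j\to\infty$. The quantity $I:=\int\rho^{1/2}\eta^2$ is finite. Since $\rho^2\le C\rho^{1/2}$, inequality \eqref{eqn:step2} gives
\[
\int a^2z^2\eta^2\le C\Big(\frac V{R^2}+\frac IR\Big).
\]
By \eqref{eqn:step3} and the Cauchy--Schwarz inequality,
\[
I\le C\,V^{1/2}\Big(\frac V{R^2}+\frac IR\Big)^{1/2}+C\,\frac VR\le\frac12I+C\,\frac VR .
\]
Hence $\int_{B_R}\rho^2\le CI\le CV/R$, which proves \eqref{eqn:energy}.
\end{proof}

\section{Proof of Theorems \ref{thm:AC} and \ref{thm:general}}

We start with Theorem \ref{thm:general}.

\begin{proof}[Proof of Theorem \ref{thm:general}]
If $|u|=1$ at some point, then $u\equiv\pm1$ by the strong maximum principle, because $f(\pm1)=0$. So we assume that $|u|<1$ and use the notation of Section 3.

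We claim that $z$ vanishes somewhere. Suppose instead that $z>0$ on $\M$. Then $\M$ is noncompact, since otherwise $\eta=1$ would violate \eqref{eqn:hardy1}. By stability and Lemma \ref{lem:FCS}(i), there is a smooth $\psi>0$ with $\Delta\psi=f'(u)\psi$. We take
\[
\ell=\log\rho+\log\psi,\qquad h=2b(v),
\]
which is the choice \eqref{eqn:choice}. By \eqref{eqn:Drho} and \eqref{eqn:b},
\begin{align*}
\Delta\ell+\frac12|\nabla\ell|^2&=\frac{\Delta\rho}\rho+\frac{\Delta\psi}\psi-\frac12\Big|\nabla\log\frac\psi\rho\Big|^2\\
&=2b^2-2b'+b'\big(1-|\nabla v|^2\big)-\frac12\Big|\nabla\log\frac\psi\rho\Big|^2 .
\end{align*}
Since $b'>0$, we also have $\frac12h^2-|\nabla h|=2b^2-2b'|\nabla v|$. Subtracting, we find that the function in \eqref{eqn:S} is
\begin{equation}\label{eqn:squares}
S=b'\,\big(1-|\nabla v|\big)^2+\frac12\Big|\nabla\log\frac\psi\rho\Big|^2 .
\end{equation}
It is positive because $z>0$. Proposition \ref{prop:alternative} now gives \eqref{eqn:iso} for one choice of the sign. By Proposition \ref{prop:energy} and $\vol(B_R)\le\frac{4\pi}3R^3$,
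\[
\int_{B_R}\rho^2\le CR^2\qquad\forall\,R\ge1 .
\]
For $R\ge2$, we insert $\eta=\big(1-\log^+r/\log R\big)^+$ in \eqref{eqn:hardy1}, where $r$ is the distance from $o$. Summing over dyadic annuli, we obtain
\[
\int_{B_1}b'\rho^2z\le\frac1{\log^2R}\int_{B_R\setminus B_1}\frac{\rho^2}{r^2}\le\frac C{\log R}.
\]
Letting $R\to\infty$ contradicts $z>0$, and the claim is proved.

Thus equality holds in \eqref{eqn:modica} at some point, and we are in the situation of Theorem~1 of \cite{FO}. We recall the argument. By \eqref{eqn:Dz} and the strong maximum principle, the nonnegative function $z$ vanishes identically. Then \eqref{eqn:Dz} gives $\nabla^2v\equiv0$, so $\nabla v$ is a parallel unit vector field. Its flow defines an isometry from $\N\times\R$ onto $\M$, where $\N=\{v=0\}$, and under this isometry $v(p,t)=t$. The surface $\N$ is complete and has nonnegative curvature, and $u=\varphi(v)=\varphi(t)$.
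\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AC}]
The potential $F(s)=(1-s^2)^2/4$ satisfies \eqref{eqn:H}, and its profile is $\varphi(t)=\tanh(t/\sqrt2)$. It only remains to check the well-known fact that $|u|\le1$. Let $w=(u-1)^+$ and $0\le\eta\in\Lip_c(\M)$. Since $(u^3-u)w\ge w^4$, testing \eqref{eqn:AC} with $w\eta^4$ gives
\[
\int\big(|\nabla w|^2+w^4\big)\eta^4\le4\int w\eta^3|\nabla w||\nabla\eta|\le\int|\nabla w|^2\eta^4+4\int w^2\eta^2|\nabla\eta|^2 .
\]
By the Cauchy--Schwarz inequality, $\int w^4\eta^4\le16\int|\nabla\eta|^4$. A linear cutoff between $B_R$ and $B_{2R}$ yields $\int_{B_R}w^4\le C/R$, so $w\equiv0$. The same argument applies to $-u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:killing}]
A Killing field commutes with $\Delta$, so $\psi=\langle\nabla u,T\rangle$ solves $\Delta\psi=f'(u)\psi$. By the strong maximum principle $\psi>0$, and \eqref{eqn:picone} shows that $u$ is stable. As $u$ is not constant, Theorem \ref{thm:general} gives the conclusion.
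\end{proof}

\section{Proof of Theorem \ref{thm:example}}

We construct an odd solution close to $\varphi(x_m)$, and we deduce its stability from Hardy's inequality in $\R^{m-1}$. In this section $f(s)=s^3-s$, $\varphi(t)=\tanh(t/\sqrt2)$ and $0<\varepsilon<1$. All constants, including those implicit in $O(\cdot)$, depend only on $m$.

\begin{proof}[Proof of Theorem \ref{thm:example}]
\emph{Step 1: the metric.}
We use $x=(x',t)\in\R^{m-1}\times\R$ as coordinates on $\M_\varepsilon$, and we write $D$ for Euclidean derivatives. Let
\[
\Phi=\sqrt{1+\varepsilon^2|x|^2},\qquad\sigma=\frac1{\varepsilon^{-2}+|x|^2},
\]
so that $\sigma\le\varepsilon^2$ and $\sigma|x|^2\le1$. We have $D\Phi=\varepsilon\sqrt\sigma\,x$ and $0<D^2\Phi\le\varepsilon\sqrt\sigma\,\mathrm{Id}$. Hence $\M_\varepsilon$ has positive sectional curvature, and its mean curvature satisfies $0<H\le m\varepsilon\sqrt\sigma$. The induced metric is $g_{ij}=\delta_{ij}+\varepsilon^2\sigma x_ix_j$. It lies between the Euclidean metric and twice that metric, so it is complete. Moreover,
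\[
g^{ij}=\delta_{ij}-\frac{\varepsilon^2\sigma x_ix_j}{1+|D\Phi|^2},\qquad|\Delta x_i|=\frac{H\,|\partial_i\Phi|}{\sqrt{1+|D\Phi|^2}}\le m\varepsilon^2\sigma|x_i| .
\]
We apply the formula $\Delta w=g^{ij}\partial_{ij}w+\partial_iw\,\Delta x_i$. For every smooth function $k$ of one variable, it gives
\begin{equation}\label{eqn:Dk}
\big|\Delta(k(t))-k''(t)\big|\le m\varepsilon^2\sigma\big(t^2|k''(t)|+|t\,k'(t)|\big).
\end{equation}
Since $D\sigma=-2\sigma^2x$ and $|D^2\sigma|\le C\sigma^2$, we also have
\begin{equation}\label{eqn:Dsigma}
|\Delta\sigma|\le C\varepsilon^2\sigma,\qquad|\langle\nabla\sigma,\nabla t\rangle|\le2\varepsilon^2\sigma|t| .
\end{equation}

\medskip
\noindent\emph{Step 2: the solution.}
The function $\chi(t)=\varphi(t)+t\varphi'(t)$ satisfies
\[
-\chi''+f'(\varphi)\chi=2\varphi^3-2\varphi''=2\varphi .
\]
For $t\ge0$ we have $0\le\chi\le2\varphi$, and $t^2|k''|+t|k'|\le C\varphi$ for $k=\varphi$ and for $k=\chi$. On the half-space $\{t>0\}$ define
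\[
u_\pm=\varphi(t)\pm\varepsilon\sigma\chi(t).
\]
By \eqref{eqn:Dk}, \eqref{eqn:Dsigma} and Taylor's formula,
\[
\Delta u_\pm=\varphi''\pm\varepsilon\sigma\chi''+O(\varepsilon^2\sigma\varphi),\qquad f(u_\pm)=f(\varphi)\pm\varepsilon\sigma f'(\varphi)\chi+O(\varepsilon^2\sigma\varphi).
\]
Therefore
\[
-\Delta u_\pm+f(u_\pm)=\varepsilon\sigma\varphi\,\big(\pm2+O(\varepsilon)\big).
\]
For small $\varepsilon$, the functions $u_-\le u_+$ are thus a subsolution and a supersolution. The method of sub- and supersolutions on an exhaustion of $\{t>0\}$, together with interior estimates, provides a solution $u$ on $\{t>0\}$ with $u_-\le u\le u_+$. It vanishes continuously on $\{t=0\}$, so it is smooth up to that hyperplane. The reflection $t\mapsto-t$ is an isometry and $f$ is odd. Hence the odd extension of $u$ solves \eqref{eqn:AC} on $\M_\varepsilon$, and
\begin{equation}\label{eqn:close}
|u-\varphi(t)|\le2\varepsilon\sigma .
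\end{equation}
In particular $u$ is not constant. Also $\limsup_{|x|\to\infty}|u|\le1$, so $|u|<1$ by the maximum principle.

\medskip
\noindent\emph{Step 3: stability.}
Let $\omega=\varphi'(t)$. Since $\varphi'''=f'(\varphi)\varphi'$ and $|\varphi''|+|\varphi'''|\le C\varphi'$, estimates \eqref{eqn:Dk} and \eqref{eqn:close} give
\[
\Big|\frac{\Delta\omega}\omega-f'(u)\Big|\le C\varepsilon\sigma(1+t^2).
\]
For $\eta\in\Lip_c(\R^m)$ set
\[
\mathcal D=\int_{\R^m}\omega^2|D\eta|^2\,dx,\qquad I_0=\int_{\R^m}\sigma\omega^2\eta^2\,dx,\qquad I_2=\int_{\R^m}t^2\sigma\omega^2\eta^2\,dx .
\]
By \eqref{eqn:picone} and the comparison of $g$ with the Euclidean metric,
\begin{equation}\label{eqn:Qlower}
Q_u(\omega\eta)\ge\frac12\mathcal D-C\varepsilon(I_0+I_2).
\end{equation}
We have $\sigma\le|x'|^{-2}$ and $m-1\ge3$. Hardy's inequality on each hyperplane $\{t=\text{const}\}$ therefore gives
\[
I_0\le\frac4{(m-3)^2}\,\mathcal D .
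\]
This is the only place where $m\ge4$ is used.

To bound $I_2$, we integrate $\partial_t\big(t|t|\sigma\omega^2\eta^2\big)$ over $\R^m$. Since $\partial_t\omega=-\sqrt2\,\varphi\omega$, $t\,\partial_t\sigma\le0$ and $t^2\sigma\le1$, we get
\[
\sqrt2\int_{\R^m}|\varphi|\,t^2\sigma\omega^2\eta^2\,dx\le\int_{\R^m}\sigma\omega^2\big(|t|\eta^2+t^2|\eta||\partial_t\eta|\big)\,dx\le\sqrt{I_2}\,\big(\sqrt{I_0}+\sqrt{\mathcal D}\big).
\]
As $\varphi(1)>1/2$, we have $t^2\le1+2|\varphi(t)|t^2$. It follows that $I_2\le I_0+C\sqrt{I_2\,\mathcal D}$, and so $I_2\le C\mathcal D$. By \eqref{eqn:Qlower},
\[
Q_u(\omega\eta)\ge\Big(\frac12-C\varepsilon\Big)\mathcal D\ge0
\]
for small $\varepsilon$. Every function in $\Lip_c(\M_\varepsilon)$ has the form $\omega\eta$, so $u$ is stable.
\end{proof}

\end{document}
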